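\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Odd order actions and Donaldson's theorem]{Odd order actions, coinvariant lattices and Donaldson's theorem for indefinite $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Donaldson's diagonalisation theorem for smooth actions of odd prime order $p$ on indefinite $4$-manifolds. The action is assumed trivial on $H^+$, and the conclusion concerns the coinvariant lattice. First, we bound certain minimal vectors of the dual lattice in terms of $b^+$. The bound is attained by elliptic surfaces with torsion sections. Second, for $p=3$, $b^+\le 2$ and $H^2$ a permutation module, we prove that the coinvariant lattice is standard. The $K3$ surface shows that this fails for $b^+=3$. Third, for every odd $p$ we obtain non-smoothable actions on connected sums of $\CP$ and $\CPb$ with any $b^+\ge1$. Finally, we obstruct the extension of actions on sums of Brieskorn spheres over indefinite $4$-manifolds. The proofs use equivariant instantons of rank $p$.
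\end{abstract}

\maketitle

\section{Introduction}

Baraglia and Hekmati \cite{bh} used equivariant Seiberg--Witten--Floer cohomology to show that many cyclic actions on Brieskorn spheres, and on their connected sums, do not extend over homology balls or definite $4$-manifolds. Definiteness enters such arguments through the Euler class of the representation $H^+$. For a group of odd order this class is zero as soon as $H^+$ has a non-zero invariant vector. In this paper we obtain obstructions in exactly the situation where all of $H^+$ is invariant. We assume neither a spin structure nor the non-vanishing of any gauge-theoretic invariant.

Throughout, $p$ is an odd prime and $G=\langle g\rangle\cong\Z_p$ acts smoothly and non-trivially on a closed, connected, oriented $4$-manifold $X$ with $H_1(X;\Z)=0$. Put $H=H^2(X;\Z)$ and $b^+=b^+(X)$. The \emph{coinvariant lattice} is $\Lambda=(H^G)^\perp\subset H$, and $\Lambda^*\subset\Lambda\otimes\R$ is its dual. We say that $G$ \emph{acts trivially on $H^+$} if $\Lambda$ is negative definite. This is automatic when $b^+\le1$. On a negative definite lattice we write $\langle x,y\rangle=-x\cdot y$ and $|x|^2=\langle x,x\rangle$.

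\subsection{Minimal vectors of the coinvariant lattice}

The group $G$ acts trivially on $\Lambda^*/\Lambda$, so it permutes the shortest vectors of each coset.

\begin{theorem}\label{thm:short}
Suppose that $b^+\ge1$ and that $G$ acts trivially on $H^+$. Let $v\in\Lambda^*\setminus\Lambda$, and suppose that the shortest vectors of $v+\Lambda$ are precisely $v,gv,\dots,g^{p-1}v$. Then
\[
|v|^2\le\frac{p-1}{2p}\,(1+b^+).
\]
\end{theorem}

Equality occurs on every elliptic surface over $\mathbb{CP}^1$ with $\chi(\mathcal O)\ge1$ and a section of order $p$ (Proposition \ref{prop:sharp}). In particular, for $p=3$ and $p=5$ the bound is attained for every odd value of $b^+$.

For involutions, diagonalisation theorems in which only the anti-invariant lattice is definite were proved by Fr{\o}yshov \cite{fro2} and Nakamura \cite{nak} for free actions, and by Konno--Miyazawa--Taniguchi \cite{kmt} for actions with two-dimensional fixed set. The Seiberg--Witten proofs combine the involution with charge conjugation, which is not possible in odd order. For odd order there are strong results on definite manifolds \cite{hl,bar2}, on spin manifolds and the $K3$ surface \cite{kiy,ln}, and when $H^+$ has non-zero Euler class \cite{bar1}. None of these hypotheses is needed in Theorem \ref{thm:short}.

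\subsection{Diagonalisation for actions of order three}

Let $p=3$ and suppose that $H$ is a permutation module. If $X$ is simply connected and $G$ has a fixed point, this is equivalent to every fixed surface being a sphere \cite{ed}. For example it holds when the fixed points are isolated. Let $\omega=e^{2\pi i/3}$ act on $\Lambda^*$ as $g$, and let $h$ be the Hermitian form with $h(v,v)=\frac32|v|^2$. Then $(\Lambda^*,h)$ is a unimodular lattice over $\Z[\omega]$ (see \S\ref{sec:three}). The diagonal lattice $\Z[\omega]^r$ corresponds to $\Lambda\cong(-A_2)^{\oplus r}$. It arises by blowing up $r$ free orbits of a homologically trivial action.

\begin{theorem}\label{thm:three}
Let $p=3$. Suppose that $G$ acts trivially on $H^+$ and that $H$ is a permutation module.
\begin{itemize}
\item[(1)] If $b^+\le2$, then $(\Lambda^*,h)$ is diagonal.
\item[(2)] If $b^+\ge1$, then $\Lambda^*$ is generated by the vectors with $h(v,v)\le(b^++1)/2$.
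\item[(3)] Let $b^+\ge1$ and let $\varphi_1,\dots,\varphi_k\colon\Lambda^*/\Lambda\to\Z_3$ be linearly independent. Then some $v\in\Lambda^*$ has $\varphi_1(v)=\dots=\varphi_k(v)=1$ and $h(v,v)\le k+(b^+-1)/2$. In particular, in an orthogonal decomposition of $(\Lambda^*,h)$, at most $(b^+-1)/2$ non-zero summands have no vector of norm one.
\end{itemize}
\end{theorem}

Part (1) is optimal. A symplectic automorphism of order three of a $K3$ surface has isolated fixed points and acts trivially on $H^+$. Its coinvariant lattice is the Coxeter--Todd lattice, which has no roots \cite{nik,gs}.

\subsection{Permuted summands and non-smoothable actions}

A non-zero vector $v$ of a definite lattice $L$ is \emph{relevant} if $\pm v$ are the only shortest vectors of $v+2L$. Every shortest non-zero vector is relevant. The next result holds for all odd primes, with no condition on the fixed set.

\begin{theorem}\label{thm:perm}
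Suppose that $b^+\ge1$, that $G$ acts trivially on $H^+$, and that there is an orthogonal decomposition
\[
H=H'\oplus L\oplus gL\oplus\dots\oplus g^{p-1}L.
\]
If $L=L_1\oplus\dots\oplus L_k$ orthogonally and $v_i\in L_i$ is relevant for each $i$, then
\[
\sum_{i=1}^k\left(|v_i|^2-1\right)\le\frac{b^+-1}{2}.
\]
In particular, $L$ is diagonal if $b^+\le2$.
\end{theorem}

\begin{corollary}\label{cor:nonsmooth}
Let $a\ge1$, let $k$ be even with $2k\ge a$, and let $n\ge8pk$. Then $X=\#a\CP\#n\CPb$ has a locally linear $\Z_p$-action such that the isometry of $H$ induced by its generator is not induced by a diffeomorphism of order $p$, for any smooth structure on $X$. If $a\ge2$, this isometry is induced by a diffeomorphism of the standard smooth structure.
\end{corollary}
\begin{proof}
Start with a homologically trivial action on $\#a\CP\#(n-8pk)\CPb$ contained in a circle action. Along a free orbit, attach $p$ copies of the simply connected topological manifold with form $(-E_8)^{\oplus k}$. Since $k$ is even, the result has zero Kirby--Siebenmann invariant and is homeomorphic to $X$ \cite{fre}. For a smooth action inducing the same isometry, Theorem \ref{thm:perm} would give $k\le(a-1)/2$. The last assertion is Wall's theorem \cite{wall}.
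\end{proof}

\subsection{Non-extension results over indefinite $4$-manifolds}

For $k\ge2$ let $Z_k=\Sigma(2,2k-1,4k-3)$. Let $Y_k$ be the connected sum of $p$ copies of $Z_k$, attached along a free orbit of a linear action on $S^3$. The action on $Y_k$ extends locally linearly over a contractible manifold \cite{fre}. Since $Z_k$ is an integral surgery on a torus knot, $Y_k$ also bounds a smooth simply connected manifold with $b_2=p$.

\begin{corollary}\label{cor:bri}
Suppose that the action on $Y_k$ extends smoothly over a compact oriented $W$ with $H_1(W;\Z)=0$. If the extension is homologically trivial, or more generally has positive definite coinvariant lattice, then $b^-(W)\ge2k-1$.
\end{corollary}
\begin{proof}
The sphere $Z_k$ bounds a plumbing with form $-\Gamma_{4k}$, where $\Gamma_{4k}=D_{4k}+\Z v$ and $v=(\frac12,\dots,\frac12)$; see \cite{fro1}. Glue the equivariant boundary sum of $p$ such plumbings to $-W$. The result $X$ has $b^+=b^-(W)$, which is positive by Donaldson's theorem \cite{don2}. Every coordinate of a vector in $v+2\Gamma_{4k}$ has absolute value at least $\frac12$, with equality throughout only for $\pm v$. So $v$ is relevant, $|v|^2=k$, and Theorem \ref{thm:perm} applies.
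\end{proof}

The corresponding results of \cite{bh} concern fillings with $b^-(W)=0$. We also obtain a constraint on extensions of the actions studied there.

\begin{corollary}
Let $\Z_3$ act on a Brieskorn homology sphere $Y$, with either orientation, through the Seifert circle action. Suppose that the action extends smoothly over $W$, where $H_1(W;\Z)=0$, $b^+(W)\le1$ and $H^2(W;\Z)$ is a permutation module. Then the coinvariant lattice of $W$ is a sum of copies of $-A_2$.
\end{corollary}
\begin{proof}
The circle action extends over a star-shaped plumbing with boundary $-Y$ and $b^+\le1$ \cite{or}. Glue this to $W$ and apply Theorem \ref{thm:three}(1).
\end{proof}

\begin{remark}
Two questions are left open. We do not prove an analogue of Theorem \ref{thm:three} for $p\ge5$, because the lattice argument in \S\ref{sec:three} is special to $\Z[\omega]$. For $p=3$ and general $b^+$, we do not bound the rank of the non-diagonal summands.
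\end{remark}

\subsection{Structure of the paper}

In \S\ref{sec:lattice} we state a general inequality, Theorem \ref{thm:main}, of which Theorem \ref{thm:short} is a special case. In \S\ref{sec:inst} we study $G$-invariant instantons of rank $p$. The character group of $G$ acts on their moduli space, and the fixed points are the connections induced from line bundles. In \S\ref{sec:loc} we prove the inequality by localising at these points modulo $p$. Theorem \ref{thm:three} is deduced in \S\ref{sec:three}. Theorem \ref{thm:perm} and the case of equality are treated in \S\ref{sec:perm}.

The idea of tensoring with a flat line bundle and counting the resulting twisted reducibles is due, in rank two, to Fr{\o}yshov \cite{fro2}. It builds on the argument of Fintushel--Stern \cite{fs}. The use of minimal vectors together with cut-down moduli spaces follows \cite{fro1}. The perturbations in higher rank are those of Kronheimer \cite{kr}.

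\section{Coinvariant lattices and the main inequality}\label{sec:lattice}

From now on $G$ acts trivially on $H^+$. We identify $H$ with $H_2(X;\Z)$.

\subsection{The coinvariant lattice}

Set $N=1+g+\dots+g^{p-1}$, so that $\Lambda=\ker N$. For $c\in H$ write $\bar c=c-Nc/p$. Since $H$ is unimodular, $c\mapsto\bar c$ maps $H$ onto $\Lambda^*$. We have
\begin{equation}\label{eq:glue}
\bar c\in\Lambda\iff Nc\in pH,
\end{equation}
and $\Lambda^*/\Lambda$ is a vector space over $\Z_p$. The map $c'\mapsto\bar c'$ is a bijection from $\{c'\in H\mid Nc'=Nc\}$ to $\bar c+\Lambda$.

The action is not free, since otherwise $1+b^+=p(1+b^+(X/G))=p(1+b^+)$. Its fixed set consists of points and orientable surfaces $F_1,\dots,F_s$. Blowing up a point of a fixed surface creates an isolated fixed point, and only adds an invariant summand $\langle-1\rangle$ to $H$. We therefore assume that \emph{$G$ has an isolated fixed point}.

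Let $\mathcal O(F_l)$ be the equivariant line bundle with an invariant section vanishing transversely along $F_l$. The group acts non-trivially on its fibres over $F_l$, and trivially on its fibres over the other fixed components.

\begin{lemma}\label{lem:functional}
For every linear map $\varphi\colon\Lambda^*/\Lambda\to\Z_p$ there is an $x\in H$ with $x\cdot F_l=0$ for all $l$ and $x\cdot Ny\equiv\varphi(\bar y)\pmod p$ for all $y\in H$.
\end{lemma}
\begin{proof}
Choose $y_1,\dots,y_r\in H$ projecting to a basis of $\Lambda^*/\Lambda$. We claim that the classes $F_l$ and $Ny_i$ are linearly independent in $H/pH$. Suppose $\sum a_lF_l+\sum b_iNy_i=pw$. Then $w$ is invariant, so $pw=Nw$ and $\sum a_lF_l=Nz$ for some $z\in H$.

Let $P$ be a line bundle with $c_1(P)=z$. The equivariant line bundles $\bigotimes\mathcal O(F_l)^{a_l}$ and $\bigotimes_j(g^j)^*P$ have the same first Chern class. On their quotient, $g$ acts through a function $e^{2\pi if}$, where $f$ is real because $H^1(X;\Z)=0$. The function $\sum_j(g^j)^*f$ is integer-valued, hence constant. So the quotient has the same weight at all fixed points, and the isolated fixed point shows that this weight is zero. The second bundle has weight zero at every fixed point. Hence each $a_l\equiv0\pmod p$, and then each $b_i\equiv0$ by \eqref{eq:glue}.

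By the claim and unimodularity, the image of $x\mapsto(x\cdot F_l,\,x\cdot Ny_i)$ has finite index prime to $p$ in $\Z^{s+r}$. It therefore contains a vector whose first $s$ entries are zero and whose other entries have any prescribed residues.
\end{proof}

\subsection{The main inequality}

Fix $c\in H$ such that $\bar c\notin\Lambda$ and $\bar c$ is a shortest vector of $\bar c+\Lambda$. Let
\[
\mathcal S=\{c'\in H\mid Nc'=Nc,\ |\bar c'|=|\bar c|\}.
\]
Call $x\in H$ \emph{admissible} if $x\cdot F_l=0$ for all $l$ and $x\cdot Nc\equiv0\pmod p$. Define
\[
\ell_x(c')=\sum_{j=0}^{p-1}j\,(x\cdot g^jc')\in\Z_p.
\]
Shifting the index of summation gives
\begin{equation}\label{eq:shift}
\ell_x\big(c'+(g-1)y\big)=\ell_x(c')-x\cdot Ny.
\end{equation}
In particular, for admissible $x$ the function $\ell_x$ is constant on $G$-orbits in $\mathcal S$.

\begin{theorem}\label{thm:main}
Let $b^+\ge1$. Suppose that $x_1,\dots,x_m$ are admissible, that $a_1,\dots,a_m\in\Z_p$, and that the function $\prod_{i=1}^m(\ell_{x_i}-a_i)$ on $\mathcal S$ is non-zero precisely on the orbit of $c$. Then
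\[
p\,|\bar c|^2\le m+\tfrac12(p-1)(1+b^+).
\]
\end{theorem}

Theorem \ref{thm:short} is the case $m=0$. For the other applications we use the following form.

\begin{corollary}\label{cor:sep}
Let $b^+\ge1$. Suppose that $x_2,\dots,x_k$ are admissible, and that every $c'\in\mathcal S$ with $\ell_{x_i}(c')=\ell_{x_i}(c)$ for all $i$ lies in the orbit of $c$. Then
\[
\frac{p}{p-1}\,|\bar c|^2\le k+\frac{b^+-1}{2}.
\]
\end{corollary}
\begin{proof}
Use the $(p-1)(k-1)$ factors $\ell_{x_i}-a$ with $a\neq\ell_{x_i}(c)$.
\end{proof}

\section{Equivariant instantons of rank $p$}\label{sec:inst}

In this section and the next, $c$ is as above and $b^+\ge1$.

\subsection{The moduli spaces}

For a Hermitian line bundle $P$, let $\Ind P=\bigoplus_{j=0}^{p-1}P_j$, where the $P_j$ are the translates of $P$ and $G$ permutes the summands. Take $c_1(P)=c$, so that $c_1(P_j)=g^jc$. Put $E=\Ind P$, and fix an invariant unitary connection on $\det E$.

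A \emph{$G$-connection} consists of an equivariant Hermitian bundle $E'$ of rank $p$, an equivariant isomorphism $\det E'\cong\det E$, and an invariant unitary connection $A$ on $E'$ inducing the fixed connection. Its charge is $\kappa(E')=c_2(E')-\frac{p-1}{2p}c_1(E')^2$. If $c_1(P')=c'$, then
\begin{equation}\label{eq:charge}
\kappa(\Ind P')=\tfrac p2\,|\bar c'|^2.
\end{equation}
We call $A$ \emph{irreducible} if its only parallel endomorphisms, invariant or not, are scalars. We call it \emph{induced} if it is the sum of the translates of a connection on a line bundle.

The group $\Gamma=\mathrm{Hom}(G,U(1))$ acts on $G$-connections. A character $\chi$ multiplies the action of $G$ on $E'$ by $\chi$ and leaves $A$ unchanged. The determinant is unchanged since $\chi^p=1$. If $\chi\ne1$ fixes the isomorphism class of $A$, the isomorphism is a parallel endomorphism which is not $G$-invariant. Hence $\Gamma$ acts freely on classes of irreducible connections. An induced connection is fixed by $\Gamma$: for a suitable generator, the isomorphism is
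\[
\gamma=\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1}),\qquad\zeta=e^{2\pi i/p},
\]
which has determinant one because $p$ is odd.

Choose an invariant metric. All self-dual harmonic forms are invariant, since $\Lambda$ is negative definite. As $b^+\ge1$, we can choose the metric so that no non-zero class in $H^G$ has an anti-self-dual harmonic representative. This follows from the usual argument \cite[\S4.3]{dk}, with invariant variations of the metric supported in the free part of $X$.

We consider the equation
\begin{equation}\label{eq:asd}
(F_A^+)_0+V_\eta(A)=0,
\end{equation}
where the subscript $0$ denotes the trace-free part. Here $V_\eta$ is the sum of the $G$-translates of one of the holonomy perturbations of \cite[\S3]{kr}. It depends linearly on a parameter $\eta$ in a Banach space. We use the following properties, which are established there and are preserved by summing over $G$.
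\begin{itemize}
\item[(P1)] $V_\eta$ is smooth and gauge equivariant, with compact derivative. The value $V_\eta(A)$ commutes with all $A$-parallel endomorphisms. Moreover $\|V_\eta(A)\|_{L^\infty}\le C\|\eta\|$, and the derivative is bounded by $C\|\eta\|$ as an operator on $L^2$.
\item[(P2)] If $A$ is irreducible, then the values $V_\eta(A)$, as $\eta$ varies, are dense in the space of invariant self-dual $\mathfrak{su}(E')$-valued forms. So for generic $\eta$ all irreducible solutions are regular points of the equivariant moduli spaces.
\item[(P3)] Uhlenbeck compactness holds for \eqref{eq:asd}. The convergence is in $L^q_1$, for all finite $q$, away from finitely many points.
\end{itemize}
Equation \eqref{eq:asd} does not involve the action of $G$ on the bundle, so $\Gamma$ preserves it. We take $\eta$ generic and small. Let $M(E')$ be the space of isomorphism classes of solutions on $E'$, and let $\ind(E')$ be its expected dimension. Set $M=M(E)$.

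\subsection{Reducible solutions}

\begin{lemma}\label{lem:red}
Let $A$ be a solution of \eqref{eq:asd} on a bundle $E'$ with $\kappa(E')\le\kappa(E)$. Then the only invariant parallel endomorphisms of $A$ are scalars. If $A$ is reducible, then $\kappa(E')=\kappa(E)$ and $A$ is induced from a line bundle with first Chern class in $\mathcal S$. Each orbit in $\mathcal S$ gives exactly one such solution up to isomorphism.
\end{lemma}
\begin{proof}
Suppose that $E'$ has an invariant parallel subbundle $E_1$ of rank $r$, with $0<r<p$. The class $p\,c_1(E_1)-rNc\in H^G$ is non-zero by \eqref{eq:glue}. It is represented by a multiple of a component of $(F_A)_0$. The $L^2$-norm of this form is bounded in terms of $\kappa(E)$, and its self-dual part is $O(\|\eta\|)$. Only finitely many classes satisfy the first bound, and none of them is anti-self-dual. So no such $E_1$ exists when $\eta$ is small.

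Thus $G$ acts on the semisimple algebra of parallel endomorphisms with only the scalars fixed. It must be transitive on the simple factors. If there is one factor, then $g$ acts by an inner automorphism and fixes a maximal commutative subalgebra, so the algebra is $\C$. If there are $p$ factors, then each is isomorphic to the fixed algebra. In that case the algebra is $\C^p$ and $A$ is induced from a line bundle $P'$. Its class $c'$ satisfies $Nc'=Nc$. By \eqref{eq:charge} and the minimality of $\bar c$, we have $c'\in\mathcal S$ and $\kappa(E')=\kappa(E)$.

For induced connections with the given determinant, the unperturbed equation is linear. Its deformation complex is the part of
\begin{equation}\label{eq:prym}
\Omega^0(X)\xrightarrow{d}\Omega^1(X)\xrightarrow{d^+}\Omega^+(X)
\end{equation}
annihilated by $N$. This part is acyclic, since $b_1(X)=0$ and all self-dual harmonic forms are invariant. So there is exactly one solution up to gauge. By (P1) and the contraction mapping principle, the same holds for small $\eta$, and the linearised complex remains acyclic.
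\end{proof}

Let $z_0\in M$ be the solution induced from $P$. The endomorphism $\gamma$ acts on the invariant deformation complex at $z_0$. The part on which it acts trivially is the acyclic complex just considered. The rest is, up to a compact perturbation, the sum over $1\le j\le(p-1)/2$ of the complex \eqref{eq:prym} twisted by $P_j\otimes P_0^{-1}$. On this summand $\gamma$ acts by $\zeta^{\pm j}$, and the complex index is $|c-g^jc|^2-(1+b^+)$. Since $\sum_{j=1}^{p-1}|c-g^jc|^2=2p|\bar c|^2$, we obtain the even integer
\begin{equation}\label{eq:dim}
D:=\ind(E)=2p\,|\bar c|^2-(p-1)(1+b^+).
\end{equation}
The only automorphisms of $z_0$ are scalars. So a neighbourhood of $z_0$ in $M$ is the zero set of a $\Gamma$-equivariant Kuranishi map
\begin{equation}\label{eq:kur}
\psi\colon\mathcal H^1\to\mathcal H^2,\qquad\dim\mathcal H^1-\dim\mathcal H^2=D.
\end{equation}
This map is defined near $0$ and is transverse to zero away from $0$. The group $\Gamma$ acts freely on $\mathcal H^i\setminus\{0\}$ for $i=1,2$.

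\subsection{Orientations}

\begin{lemma}\label{lem:or}
The irreducible part of $M$ has a $\Gamma$-invariant orientation, induced by an orientation of the determinant line.
\end{lemma}
\begin{proof}
We adapt Donaldson's excision argument \cite{don2}, \cite[\S7.1]{dk}. First we construct an invariant almost complex structure outside a finite invariant union of disjoint balls. If $w$ is characteristic, then so is the invariant class $Nw$. The corresponding spin$^c$-structure admits a lift of $G$, since $H_1(X;\Z)=0$. Twist it by powers of the $\mathcal O(F_l)$, so that $S^+$ has a fixed line along each $F_l$. A generic invariant section of $S^+$ has finitely many zeros on the fixed set. Outside small balls about these it has finitely many further zeros. Where it is non-zero it defines the almost complex structure.

Let $u$ be an invariant gauge transformation of $E$ of determinant one. It can be deformed to the identity on the balls. Indeed, the possible values of $u$ form the connected group $SU(p)$ at a free point. At a fixed point they form a maximal torus, because the fibre of $E$ is the regular representation.

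Now compare the family of deformation operators over the circle defined by $u$ with the constant family. They agree on the balls. On the complement, the symbol of $d^*+d^+$ is complex linear. By excision, the difference of the invariant index bundles comes from a complex virtual bundle, and so is orientable. Hence $u$ preserves the orientation of the determinant line. So does $\gamma$, since it has odd order.
\end{proof}

\subsection{The compactification}

An ideal solution is a pair $([A],\xi)$, where $[A]\in M(E')$ and $\xi$ is an effective invariant $0$-cycle on $X$ of degree $\kappa(E)-\kappa(E')$. Let $Z$ be the closure of $M$ in the space of ideal solutions, with the Uhlenbeck topology. By (P3), it is a compact metrisable $\Gamma$-space. By Lemma \ref{lem:red}, every point of $Z\setminus M$ has $A$ irreducible. So $Z^\Gamma$ is a finite subset of $M$, consisting of induced solutions.

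\begin{lemma}\label{lem:bubble}
Let $([A],\xi)\in Z$ with $[A]\in M(E')$. Suppose that the support of $\xi$ consists of $f$ free orbits, $e_0$ isolated fixed points and $e_2$ points of fixed surfaces. Then
\[
\ind(E')\le D-4pf-2e_0-4e_2.
\]
Consequently the points of $Z$ of this type lie in a countable union of manifolds of dimension at most $D-(4p-4)f-2e_0-2e_2$.
\end{lemma}
\begin{proof}
Take a sequence in $M$ converging to $([A],\xi)$, and apply the bubble tree construction \cite{tau,fee}. It can be carried out equivariantly. If curvature concentrates at scale $\lambda$ within distance $O(\lambda)$ of the fixed set, we centre the rescaling at a fixed point. Otherwise the $p$ translates of the concentration are disjoint at that scale. The perturbation is bounded in $L^\infty$, so it disappears under rescaling. Each bubble is therefore an instanton on $\R^4$, which either occurs in a free orbit or is invariant under a linear action of $G$. The annuli between successive scales carry no charge in the limit, and over them the equivariant bundle is a product. So $E$ is obtained from $E'$ by successive equivariant connected sums with the bundles of the bubbles. At least one non-flat bubble lies over each point of $\xi$.

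By excision, $D-\ind(E')$ is the sum of the indices of the bubbles, framed at infinity. Flat bubbles contribute zero. A free orbit of bubbles of charge $q\ge1$ contributes $4pq$.

An invariant bubble contributes the dimension of a component of the $G$-fixed set in the smooth moduli space of framed instantons on $\R^4$. The cyclic group $G$ preserves a complex structure on $\R^4$ compatible with the orientation. It then acts holomorphically on the moduli space \cite{don1}, so this dimension is even. For a non-flat bubble, dilations and translations along $(\R^4)^G$ act locally freely. The dimension is therefore at least $2$ over an isolated fixed point, and at least $4$ over a fixed surface.

This proves the inequality. For the last statement, $M(E')$ is regular at $[A]$, and the support of $\xi$ moves in $4f+2e_2$ dimensions.
\end{proof}

\subsection{Line bundles}

Let $x$ be admissible, and represent it by a connected embedded surface $\Sigma$. Since $x\cdot F_l=0$, we can remove the intersections with each $F_l$ by tubing. So we may take $\Sigma$ disjoint from the fixed set. Let $U_\Sigma\subset Z$ be the open set on which the support of $\xi$ misses $\Sigma$. It contains $M$.

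\begin{lemma}\label{lem:line}
For each $a\in\Z_p$ there is a $\Gamma$-equivariant complex line bundle on $U_\Sigma$ whose weight at the fixed point given by $c'\in\mathcal S$ is $\ell_x(c')-a$.
\end{lemma}
\begin{proof}
Take the determinant line of the $\bar\partial$-operator on $\Sigma$ coupled to $A$. By Lemma \ref{lem:red}, the automorphisms of the $G$-connections in $Z$ are the scalar $p$-th roots of unity. They act on the line with weight $x\cdot Nc+p(1-\mathrm{genus}(\Sigma))\equiv0\pmod p$. So the line descends to $U_\Sigma$. It is a continuous line bundle, since convergence in $U_\Sigma$ implies $L^q_1$ convergence near $\Sigma$. The group $\Gamma$ does not change $A$, so it acts on this bundle. At an induced solution $\gamma$ acts with weight
\[
\sum_jj\,\big(x\cdot g^jc'+1-\mathrm{genus}(\Sigma)\big)\equiv\ell_x(c')\pmod p.
\]
Finally, twist by a character of $\Gamma$.
\end{proof}

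\section{Localisation modulo $p$}\label{sec:loc}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:dim}, we must show that $D\le2m$. Suppose instead that $n=D/2>m$.

Represent $x_1,\dots,x_m$ by surfaces $\Sigma_i$ as above, in general position, so that no point lies on $G\Sigma_i$ for three different values of $i$. For $i\le m$, let $U_i=U_{\Sigma_i}$ and let $\mathcal L_i$ be the bundle of Lemma \ref{lem:line} for $(x_i,a_i)$. For $m<i\le n$, let $U_i=Z$ and $\mathcal L_i=Z\times\C$, with $\Gamma$ acting by weight one. Every $\mathcal L_i$ has non-zero weight at $z_0$. At each other fixed point, some $\mathcal L_i$ with $i\le m$ has weight zero.

\smallskip
\emph{Step 1: avoiding the ideal solutions.}
Consider tuples $(s_1,\dots,s_{n-1},\sigma)$. Here $s_i$ is a continuous equivariant section of $\mathcal L_i$ over $U_i$, and $\sigma\colon Z\times[0,1]\to\C$ is continuous with $\sigma_0=\sigma(\cdot,0)$ an equivariant section of $\mathcal L_n$. With the compact-open topology these tuples form a Fr\'echet space. The following conditions define a non-empty open subset $\mathcal T$:
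\begin{itemize}
\item[(i)] $\mathrm{Re}\,\sigma_1>0$ on $Z$;
\item[(ii)] at each fixed point other than $z_0$, some $s_i$ with $i\le m$ is non-zero.
\end{itemize}
Say that a tuple \emph{vanishes at} $(z,t)$ if $\sigma_t(z)=0$ and $s_i(z)=0$ for all $i$ with $z\in U_i$.

Write $Z\setminus M$ as a countable union of compact invariant sets $K$, on each of which the type $(f,e_0,e_2)$ and the set $I=\{i\le n-1\mid z\in U_i\}$ are constant. We can arrange that each $K$ lies in a free $\Gamma$-manifold as in Lemma \ref{lem:bubble}. A free orbit meets at most two of the $\Sigma_i$ and a fixed point meets none, so $|I|\ge n-1-2f$. The dimension of the manifold is at most
\[
2n-4f-2\le2|I|.
\]
For $f=0$ this holds because $e_0+e_2\ge1$. For $f\ge1$ it holds because $(4p-4)f\ge4f+2$.

The tuples which vanish nowhere on $K\times[0,1]$ form an open set. This set is also dense. Indeed, since the action is free, a small equivariant perturbation makes $(s_i)_{i\in I}$ smooth and transverse to zero near $K$. It then has finitely many zeros $z$ in $K$. A small perturbation of $\sigma$, equivariant at $t=0$, makes it non-zero on the arcs $\{z\}\times[0,1]$.

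By Baire's theorem, some tuple in $\mathcal T$ vanishes nowhere on $(Z\setminus M)\times[0,1]$. The set on which a tuple vanishes is closed in $Z\times[0,1]$. For this tuple it is therefore a compact subset of $M\times[0,1]$. By (ii) it avoids all fixed points other than $z_0$. These properties persist under small perturbations supported near this compact set.

\smallskip
\emph{Step 2: counting zeros.}
Put $s=(s_1,\dots,s_{n-1},\sigma_0)$. It is an equivariant section of a bundle of real rank $D$ over $M$. In the Kuranishi model \eqref{eq:kur}, choose a small invariant ball $B\subset\mathcal H^1$ whose boundary is transverse to $\psi^{-1}(0)$. Over $B\cap\psi^{-1}(0)$, identify the bundle with its fibre $\mathcal V$ at $z_0$. The group $\Gamma$ acts freely on $\mathcal V\setminus\{0\}$.

After a small equivariant perturbation, $s$ has no zeros on the $(D-1)$-manifold $\partial B\cap\psi^{-1}(0)$, and its zeros outside $B$ are transverse. These zeros are finite in number and lie in free orbits. By Lemma \ref{lem:or}, their signed count is divisible by $p$.

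Extend $s$ equivariantly over $B$. Extend the homotopy $\sigma$ as well, preserving (i). The map
\[
(\psi,s)\colon\partial B\to(\mathcal H^2\oplus\mathcal V)\setminus\{0\}
\]
is equivariant, and normalises to a map between free $\Gamma$-spheres of the same dimension. The induced map of lens spaces is an isomorphism on fundamental groups, hence on cohomology with $\Z_p$ coefficients. So its degree $d$ is prime to $p$.

Finally, perturb $\psi$ inside $B$, non-equivariantly, so that zero is a regular value. After deleting the fixed points other than $z_0$, this replaces $M$ by an oriented $D$-manifold $M'$. The section $s$ has compact zero set on $M'$, and its algebraic number of zeros is congruent to $\pm d$ modulo $p$. But $(s_1,\dots,s_{n-1},\sigma_t)$ is a homotopy from $s$ to a nowhere zero section, with compact zero set in $M'\times[0,1]$. So the algebraic number of zeros is $0$, a contradiction.
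\end{proof}

\section{Actions of order three}\label{sec:three}

Let $p=3$ and let $H$ be a permutation module. Then $\Lambda/(1-g)H=H^1(G;H)=0$, so
\begin{equation}\label{eq:theta}
\Lambda=(1-g)H=(1-\omega)\Lambda^*.
\end{equation}
Take $h$ linear in its first argument. Then
\[
\langle x,(1-\omega)y\rangle=\mathrm{Tr}_{\C/\R}\big(h(x,y)/(1-\omega)\big).
\]
The inverse different of $\Z[\omega]$ is generated by $(1-\omega)^{-1}$. So \eqref{eq:theta} says that $y\in\Lambda^*$ if and only if $h(\Lambda^*,y)\subset\Z[\omega]$. That is, $(\Lambda^*,h)$ is unimodular.

\begin{lemma}\label{lem:outside}
Let $Q\subsetneq\Lambda^*$ be a $\Z[\omega]$-submodule, and let $v$ be a shortest vector of $\Lambda^*\setminus Q$. Then $v$ satisfies the hypothesis of Theorem \ref{thm:short}.
\end{lemma}
\begin{proof}
If $v=(1-\omega)w$ with $w\in\Lambda^*$, then $w$ is a shorter vector outside $Q$. So $v\notin\Lambda$. Suppose $v'\in v+\Lambda$ and $|v'|\le|v|$. By \eqref{eq:theta}, the vectors
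\[
w_j=\frac{v-\omega^jv'}{1-\omega},\qquad j=0,1,2,
\]
lie in $\Lambda^*$. They satisfy
\[
|w_0|^2+|w_1|^2+|w_2|^2=|v|^2+|v'|^2\le2|v|^2.
\]
The difference of any two of them is a unit multiple of $v'$. If two of them lay in $Q$, then $v'$ and $v$ would lie in $Q$. So at least two have length at least $|v|$, and the third is zero. Hence $v'$ is in the orbit of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
(2) Let $Q$ be spanned by the vectors with $h(v,v)\le(b^++1)/2$. Suppose $Q\ne\Lambda^*$. By Lemma \ref{lem:outside} and Theorem \ref{thm:short}, a shortest vector $v$ outside $Q$ has $|v|^2\le(b^++1)/3$. Then $v\in Q$, a contradiction.

(1) If $b^+$ is $1$ or $2$, then by (2) the lattice is generated by vectors of norm one. Any two such vectors are proportional or orthogonal, so the lattice is diagonal. If $b^+=0$, then $H$ is diagonal by Donaldson's theorem \cite{don2}. In that case $G$ permutes a suitable diagonal basis, and the conclusion follows.

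(3) Let $v=\bar c$ be a shortest vector with $\varphi_i(v)=1$ for all $i$. It is not in $\Lambda$, and it is shortest in its coset. By Lemma \ref{lem:functional}, for $2\le i\le k$ there is a class $x_i$ orthogonal to the fixed surfaces with
\[
x_i\cdot Ny\equiv\varphi_i(\bar y)-\varphi_1(\bar y)\pmod 3\qquad\text{for all }y\in H.
\]
These classes are admissible.

Suppose $c'\in\mathcal S$ and $\ell_{x_i}(c')=\ell_{x_i}(c)$ for all $i$. By \eqref{eq:theta} we can write $\bar c'=v+(\omega-1)w$ with $w\in\Lambda^*$. By \eqref{eq:shift}, the values $\varphi_i(w)$ are all equal. Replacing $c'$ by $gc'$ replaces $w$ by $w+\bar c'$, which adds $1$ to each value. So we may assume that $\varphi_i(w)=0$ for all $i$. Then every $\varphi_i$ takes the value $1$ on $v-w$ and on $v+\omega w$, so both vectors have length at least $|v|$.

The equation $|\bar c'|=|v|$ gives $2\langle v,(\omega-1)w\rangle=-3|w|^2$. Therefore
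\[
|v-w|^2+|v+\omega w|^2=2|v|^2-|w|^2.
\]
Hence $w=0$ and $c'=c$. Corollary \ref{cor:sep} now gives $h(v,v)\le k+(b^+-1)/2$.

For the final statement, suppose there are $k$ non-zero orthogonal summands without vectors of norm one. Choose $\varphi_i\neq0$ factoring through the projection to the $i$-th summand. Then $h(v,v)\ge2k$, so $k\le(b^+-1)/2$.
\end{proof}

\section{Permuted summands and elliptic surfaces}\label{sec:perm}

\subsection{Permuted summands}

\begin{proof}[Proof of Theorem \ref{thm:perm}]
The lattice $L$ is negative definite, because $1-g$ embeds it in $\Lambda$ and doubles the form. A non-zero vector $v$ is relevant if and only if $\langle w,v-w\rangle<0$ for all $w\ne0,v$. In particular relevant vectors are primitive. If $v$ is relevant and $v=w_0+\dots+w_{p-1}$, then
\begin{equation}\label{eq:rel}
\sum_j|w_j|^2-|v|^2=-\sum_j\langle w_j,v-w_j\rangle\ge0,
\end{equation}
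with equality only if one $w_j$ equals $v$ and the others are zero.

Take $c=v_1+\dots+v_k$. A class with $Nc'=Nc$ has the form $c'=\lambda+\sum_jg^jw_j$, where $\lambda\in\Lambda\cap H'$, $w_j\in L$ and $\sum_jw_j=c$. It satisfies
\[
|\bar c'|^2=|\lambda|^2+\sum_j|w_j|^2-\frac1p|c|^2.
\]
Applying \eqref{eq:rel} in each $L_i$, we find that $\bar c$ is shortest in its coset, and that
\[
|\bar c|^2=\frac{p-1}{p}\sum_i|v_i|^2,\qquad
\mathcal S=\Big\{\sum_ig^{j_i}v_i\ \Big|\ j_i\in\Z_p\Big\}.
\]
By primitivity and \eqref{eq:glue}, the $\bar v_i$ are linearly independent in $\Lambda^*/\Lambda$. In particular $\bar c\notin\Lambda$. Lemma \ref{lem:functional} provides admissible classes $x_2,\dots,x_k$ with $x_i\cdot Nv_l\equiv\delta_{il}-\delta_{1l}$. By \eqref{eq:shift},
\[
\ell_{x_i}\Big(\sum_lg^{j_l}v_l\Big)=\ell_{x_i}(c)-(j_i-j_1).
\]
So Corollary \ref{cor:sep} applies and gives the stated inequality.

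If $L$ is not diagonal, it has a non-zero orthogonal summand with no vectors of norm one. A shortest vector of this summand is relevant and has norm at least two, so $b^+\ge3$.
\end{proof}

\subsection{The case of equality}

\begin{proposition}\label{prop:sharp}
Let $X\to\mathbb{CP}^1$ be a relatively minimal elliptic surface with a zero section and $\chi(\mathcal O_X)=n\ge1$. Let $g$ be translation by a section of order $p$, and let $c$ be the class of the zero section. Then $v=\bar c$ satisfies the hypotheses of Theorem \ref{thm:short}, and equality holds.
\end{proposition}
\begin{proof}
The surface is simply connected and has $b^+=2n-1$. Translation fixes every holomorphic $2$-form and an averaged K\"ahler class. So $G$ acts trivially on $H^+$, and $\Lambda$ consists of algebraic classes. The $p$ torsion sections $g^jc$ are disjoint and have square $-n$. Hence
\[
|\bar c|^2=n-\frac np=\frac{p-1}{2p}(1+b^+).
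\]

Suppose $Nc'=Nc$ and $|\bar c'|\le|\bar c|$. Then $c'$ is algebraic, has degree one on the fibre, and satisfies $c'^2\ge-n$ and $K_X\cdot c'=n-2$. By Riemann--Roch its holomorphic Euler characteristic is at least one. The class $K_X-c'$ has negative degree on the fibre, so $c'$ is the class of an effective divisor $C$.

The sum of the translates of $C$ is linearly equivalent to the sum of the $p$ torsion sections. These are disjoint curves of negative square, so the two divisors are equal. Thus $C$ is one of the sections. It follows that the shortest vectors of $\bar c+\Lambda$ are the $g^j\bar c$. They are non-zero, so $\bar c\notin\Lambda$.
\end{proof}

The elliptic modular surfaces for $\Gamma(3)$ and $\Gamma_1(5)$ have $n=1$. Generic base changes of them give examples for $p=3$ and $p=5$ with every $n\ge1$.

\end{document}
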